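\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

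\title[Roots of cubic congruences to prime power moduli]{The distribution of roots of cubic congruences to prime power moduli and the $p$-adic digits of cubic irrationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This note concerns the roots of an irreducible cubic polynomial modulo $p^k$, where the exponent $k$ is fixed and the prime $p$ varies.
We prove that the roots, divided by $p^k$, are equidistributed modulo one.
More precisely, the first $k$ digits of a $p$-adic root and of its square are jointly equidistributed.
It follows that hyper-Kloosterman sums in three variables to the moduli $p^k$, $k\geq 2$, with a fixed non-cube parameter, cancel when summed over $p$.
The proof covers the ideals of the cubic field by short arithmetic progressions whose discriminants have only small prime factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\ZZ[X]$ be an irreducible cubic polynomial and fix $k\geq 2$.
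For all but finitely many primes $p$, the solutions of $f(\nu)\equiv 0 \bmod p^k$ are the truncations of the roots
\begin{equation}
\label{eq:digits}
\nu=a_0+a_1p+a_2p^2+\cdots,\qquad 0\leq a_j<p,
\end{equation}
of $f$ in $\ZZ_p$.
By the prime ideal theorem there are asymptotically $x/\log x$ pairs $(p,\nu)$ with $p\leq x$.
Theorem \ref{thm:primes} below shows that the fractions $(\nu \bmod p^k)/p^k$ attached to these pairs become equidistributed as $x\to\infty$.
It also shows that $a_0/p,\dots,a_{k-1}/p$ are asymptotically independent and uniform.

The first digit is the subject of a classical problem.
For quadratic polynomials its equidistribution was proved by Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{Toth}.
In higher degree, Hooley \cite{Ho64} proved equidistribution when the modulus runs over all integers, saving a power of a logarithm in the Weyl sums.
Kowalski and Soundararajan \cite{KS} traced his theorem to the Chinese remainder theorem, and they describe the case of prime moduli as an outstanding open problem; see also Hrushovski \cite{Hr}.
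Arguments of this kind need moduli with many prime factors, so they say nothing about $p^k$.

Our subject is the later digits, whose distribution is not determined by that of the first.
Statistics of roots modulo prime powers have been considered by Kitaoka \cite{Kit}, but we know of no published equidistribution theorem for a fixed irreducible polynomial, a fixed $k\geq2$ and varying $p$.
By stationary phase, the question also governs the horizontal distribution of complete exponential sums modulo $p^k$.
Distribution theorems for such sums, such as Kelmer's \cite{Kel}, average over a parameter of the sum.
Here the parameter will be fixed.

\subsection{Background on Weyl sums along lines}

\subsubsection{Quadratic setting}

We write $e(y)=\exp(2\pi iy)$, and a bar in the numerator of a fraction denotes inversion modulo the denominator.
A root of $\nu^2\equiv-1 \bmod m$ comes from a primitive representation $m=a^2+b^2$, and
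\begin{equation}
\label{eq:quadratic}
\frac{\nu}{m}\equiv-\frac{\bar a}{b}+\frac{a}{bm}\pmod 1.
\end{equation}
Along a line $b=\mathrm{const}$, the varying modulus $m$ has been exchanged for a fixed one, and the Weyl sum becomes an incomplete Kloosterman sum \cite{Ho63}.
To pass from all moduli up to $x$ to primes, the sieve of \cite{DFI} requires linear sums of level $x^{1/2-\epsilon}$ and bilinear sums with one variable up to $x^{1/3-\epsilon}$.
In \cite{DFI} both are estimated with automorphic forms.

\subsubsection{Cubic setting}

In a cubic field the moduli are norms of algebraic integers, and (\ref{eq:quadratic}) has an analogue along each line $\xi+t\eta$, $t\in\ZZ$.
The fixed modulus is now governed by the discriminant of the polynomial $N(\xi+t\eta)$, and it is far too large for the sum over $t$ to be completed.
This difficulty goes back to Hooley \cite{Ho78}.
In his work on the largest prime factor of $n^3+2$, Heath-Brown \cite{HB1} kept only lines whose modulus factors well and applied the $q$-analogue of van der Corput's method.
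His result was extended to monic cubics by Ermoshin \cite{Erm}, and to every degree by Hu \cite{Hu} and Lee \cite{Lee}.
These applications allow one to work with a convenient subset of the moduli, whereas we have to treat them all.

Our proof has three steps.
First we show that lines whose discriminants have only small prime factors cover the ideals of norm about $M$ almost evenly.
There are nearly $M^2$ such lines.

Next we restrict to multiples of an ideal of norm $d$.
This brings in a phase of modulus $d^k$, which van der Corput's method cannot remove.
We observe that, whatever $k$ is, this phase lies in a group of polynomial size determined by the position of two poles modulo $d$ alone.
The lines therefore fall into about $d^2$ classes, rather than $d^{2k}$.

Finally, if $d\leq M^{1-\epsilon}$, most lines lie in large classes.
H\"older's inequality then removes the phase of modulus $d^k$, and the cancellation comes from the small primes in the discriminants.
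The range $d\leq M^{1-\epsilon}$ is exactly what the sieve requires.

The use of many short progressions followed by H\"older's inequality is due to Burgess \cite{Bur}, and for Kloosterman phases to Friedlander and Iwaniec \cite{FI}.
The closest precedent we know for the last step is in \cite[Section~3]{Lee}.
There an uncontrolled phase is frozen by sorting into residue classes, and the cancellation comes from a product of small primes, with the roles of the two moduli opposite to ours.

\subsection{Results}

Let $K$ be a cubic field with ring of integers $\OO$ and discriminant $\Delta_K$, and let $\chi$ be a Dirichlet character.
We fix an integral ideal $\fa$ in each ideal class and put $\Delta_\fa=N(\fa)^2\Delta_K$.
We also fix a positive integer $c$ divisible by every $\Delta_\fa$ and by the modulus of $\chi$.

A nonzero ideal $\fm\subset\OO$ of norm $m$ is \emph{admissible at $p$} if either $p\nmid m$, or $p\nmid c$ and $\fm$ has exactly one prime factor above $p$, this factor having degree one.
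It is \emph{admissible} if this holds at every $p$, in which case $\OO/\fm^j\cong\ZZ/m^j\ZZ$ for all $j$.

Let $k\geq1$ and $\alpha_1,\dots,\alpha_k\in c^{-1}\OO$, with $\alpha_k\notin\QQ$.
For admissible $\fm$ we choose integers $\nu_j\equiv\alpha_j \bmod \fm^j$ and define
\begin{equation}
\label{eq:Phi}
\Phi(\fm)=\chi(m)\,e\Big(\frac{\nu_1}{m}+\frac{\nu_2}{m^2}+\dots+\frac{\nu_k}{m^k}\Big).
\end{equation}
For other ideals we set $\Phi(\fm)=0$.

\begin{theorem}
\label{thm:multiples}
Let $0<\epsilon<1$ and $A\geq1$.
There is $\delta=\delta(k,\epsilon,A)>0$ with the following property.
Suppose that $1\leq M\leq M'\leq 2M$ and that all conjugates of the $\alpha_j$ have absolute value at most $M^A$.
Let $\fd_1,\fd_2$ be squarefree ideals of norms $d_1,d_2$.
\begin{enumerate}
\item[(i)] If $d_1\leq M^{1-\epsilon}$, then
\[
\sum_{M<N\fm\leq M'}\Phi(\fd_1\fm)\ll M^{1-\delta}.
\]
\item[(ii)] If $d_1\neq d_2$ and $d_1d_2\leq M^{1-\epsilon}$, then
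\[
\sum_{M<N\fm\leq M'}\Phi(\fd_1\fm)\overline{\Phi(\fd_2\fm)}\ll M^{1-\delta}.
\]
\end{enumerate}
The implied constants depend only on $K,c,k,\epsilon,A$.
\end{theorem}

With $\fd_1=\OO$, part (i) is a power saving for roots modulo perfect $k$th powers.
The main theorem is the corresponding statement for primes.

\begin{theorem}
\label{thm:primes}
For fixed $K,c,\chi,k$ and $A$, we have
\[
\sum_{N\fp\leq x}\Phi(\fp)=o\Big(\frac{x}{\log x}\Big)\qquad(x\to\infty),
\]
uniformly for $\alpha_1,\dots,\alpha_k$ as above whose conjugates have absolute value at most $x^A$.
\end{theorem}

\begin{corollary}
\label{cor:digits}
Let $f\in\ZZ[X]$ be any irreducible cubic and let $k\geq2$.
For a root $\nu\in\ZZ_p$ of $f$, let $a_j$ and $b_j$ be the digits of $\nu$ and $\nu^2$ as in (\ref{eq:digits}).
As $(p,\nu)$ runs over the pairs with $p\leq x$ and $x\to\infty$, the points
\[
\frac1p(a_0,\dots,a_{k-1},b_0,\dots,b_{k-1})
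\]
become equidistributed in $[0,1]^{2k}$.
In particular, the fractions $\nu/p^k$ with $\nu\in\ZZ/p^k\ZZ$ and $f(\nu)\equiv0\bmod p^k$ are equidistributed modulo one.
\end{corollary}

\begin{corollary}
\label{cor:kloosterman}
Let $a$ be an integer that is not a cube, let $k\geq2$, and put
\[
\mathrm{Kl}_3(a;q)=\frac1q\sum_{y_1y_2y_3\equiv a \bmod q}e\Big(\frac{y_1+y_2+y_3}{q}\Big).
\]
Then $\sum_{p\leq x}\mathrm{Kl}_3(a;p^k)=o(x/\log x)$.
As $p\nmid 2a$ runs over the primes congruent to $2$ modulo $3$, the numbers $\mathrm{Kl}_3(a;p^k)$ are equidistributed on the unit circle.
\end{corollary}

We do not obtain a power saving in theorem \ref{thm:primes}, because theorem \ref{thm:multiples} only just reaches the ranges needed by the sieve.
We also have no result in degree $n\geq4$, where the $d^2$ classes above become $d^{n-1}$ and these ranges are missed.

\section{Proof of theorem \ref{thm:multiples}}

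We treat both parts together, writing $D=d_1$ in (i) and $D=d_1d_2$ in (ii).
We may assume that $M$ is large and that the $\fd_i$ are admissible, so each $d_i$ is squarefree and prime to $c$.
Exponents written as $O(1)$ depend only on $k,\epsilon,A$.
The notations $X=\tO(X')$ and $X\lesssim X'$ mean $X\ll X'(\log M)^{O(1)}$.

\subsection{A family of lines}

It suffices to sum over one ideal class.
We write $\fm=\xi\fa^{-1}$ with $\xi\in\fa$, denote the summand by $G(\xi)$, and put $Y=M^{1/3}$.
A choice of basis identifies $\fa$ with $\ZZ^3$.
The usual fundamental domain for the units \cite[Chapter~VI]{Lang} gives a region $\cF\subset\RR^3$ such that our sum is
\[
\Sigma=\sum_{\xi\in\cF\cap\fa}G(\xi).
\]
On $\cF$ all conjugates $\xi^{(i)}$ have absolute value $\asymp Y$.
The boundary of $\cF$ is covered by $O(1)$ images of the unit square under maps with Lipschitz constant $O(Y)$.

Let $\fa^*$ be the fractional ideal dual to $\fa$ under the trace form.
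The dual basis identifies it with $\ZZ^3$, so that $\mathrm{Tr}(\xi\omega)=\xi\cdot\omega$.
Lengths, primitivity and cross products refer to these coordinates, and we regard $\xi\times\eta$ as an element of $\fa^*$ when $\xi,\eta\in\fa$.
The determinant formed from the conjugates of $\xi,\eta,\zeta\in\fa$ equals $\sqrt{\Delta_\fa}\,\mathrm{Tr}((\xi\times\eta)\zeta)$.
Hence the minors
\[
\omega_{ii'}=\xi^{(i)}\eta^{(i')}-\xi^{(i')}\eta^{(i)}
\]
are $\pm\sqrt{\Delta_\fa}$ times the conjugates of $\xi\times\eta$, and
\begin{equation}
\label{eq:disc}
\Delta:=\prod_{i<i'}\omega_{ii'}^2=\Delta_\fa^3\,N(\xi\times\eta)^2.
\end{equation}

All our parameters are powers of $Z=Y^{1/L}$, where $L=\lceil10^6k/\epsilon\rceil$.
We put $I=1640k$, $J=3(2L-80k-3-I)$ and
\begin{gather*}
R=Z^{1/1000},\qquad Z_0=Z^{1/10},\qquad T=\lceil Z^{80k}\rceil,\qquad H=YZ^{-80k-1},\\
Q=Z^{82k},\qquad V=Z^I=Q^{20},\qquad B=Z_0Z^{J/3},\qquad \cN=YHVB^2.
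\end{gather*}
Here $T$ will be the length of a line, $H$ the size of its direction, and $\cN$ roughly the number of lines.
We have
\begin{equation}
\label{eq:sizes}
TH\ll Y/Z,\qquad VB\leq YH/Z,\qquad Y^{1.99}\leq B\leq Y^2,\qquad \cN\geq Y^6Z^{-1900k}.
\end{equation}

By the prime ideal theorem for the principal class, $\gg Z/\log Z$ primes $\ell\in(Z,2Z]$ have the form $|N\varpi_\ell|$ with $\varpi_\ell\in\OO$.
For each we fix such a $\varpi_\ell$ with all conjugates of size $\asymp Z^{1/3}$.
We discard the $O(1)$ primes $\ell$ that divide $cD$, the discriminant of $c\alpha_k$, or, in case (ii), $d_1^k-d_2^k$.
We divide the rest into $I+J$ disjoint sets of comparable size, and define:
\begin{itemize}
\item $\cV$, the set of products of one prime from each of the first $I$ sets;
\item $\cP$, the set of products $\Pi$ of one $\varpi_\ell$ from each of the last $J$ sets;
\item $\Omega$, the set of $\omega_0\Pi$ with $\Pi\in\cP$ and $\omega_0\in\fa^*$ primitive, $|\omega_0|\leq Z_0$.
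\end{itemize}
The nonzero integer $\Delta_0=\Delta_\fa^3N(\omega_0)^2$ is $O(Z_0^6)$, so $|\Delta_0|<Z$.
Thus $\omega=\omega_0\Pi$ determines $\omega_0$ and $\Pi$.
It satisfies $B/Z_0\ll|\omega|\ll B$.
It is also primitive: multiplication by $\Pi$ is invertible modulo any $p\nmid N\Pi$, and a prime dividing $N\Pi$ divides the norm of $\omega(\fa^*)^{-1}$ only once.

By a \emph{line} we mean a pair $(\xi,\eta)\in\fa^2$ such that
\begin{equation}
\label{eq:line}
|\eta|\leq H,\qquad \xi\times\eta=v\omega\quad\text{with } v\in\cV,\ \omega\in\Omega.
\end{equation}
The set of lines is invariant under $(\xi,\eta)\mapsto(\xi\pm\eta,\eta)$.
By (\ref{eq:disc}), a line has
\begin{equation}
\label{eq:smooth}
\Delta=\Delta_0\,v^6\,N(\Pi)^2.
\end{equation}

\begin{lemma}
\label{lem:count}
The following bounds hold for vectors in $\ZZ^3$ and positive integers $v$.
\begin{enumerate}
\item[(a)] If $\eta$ is primitive and $|\eta|\ll\min(X,X')$, there are $O(XX'^2/|\eta|^2)$ vectors $\xi$ with $|\xi|\ll X$, $v\mid\xi\times\eta$ and $|\xi\times\eta|\ll vX'$.
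\item[(b)] There are $O(X^2X'^2)$ pairs of nonzero orthogonal vectors of lengths at most $X$ and $X'$.
\item[(c)] Let $H'\ll Y$. The number of pairs $(\xi,\eta)$ with $|\xi|\ll Y$, $|\eta|\leq H'$ and $\xi\times\eta=v\omega$ for a primitive $\omega$ of length $O(B)$ is $O(YH'B^2\sum_{g\mid v}g^{-1})$. If $\eta$ is required to be imprimitive, the term $g=1$ may be omitted.
\end{enumerate}
\end{lemma}

\begin{proof}
For primitive $\eta$, the lattice $\eta^\perp$ has covolume $|\eta|$.
If $|\eta|\ll X'$, it has $O(X'^2/|\eta|+X')=O(X'^2/|\eta|)$ points of length $O(X')$.
Part (a) follows, because the fibres of $\xi\mapsto\xi\times\eta$ are cosets of $\ZZ\eta$.
For (b), assume $X\leq X'$, write the first vector as $g\eta$ with $\eta$ primitive, and sum $X'^2/|\eta|$ over $\eta$ and $g$.
For (c), write $\eta=g\eta'$ with $\eta'$ primitive.
Then $g\mid v$, and we sum the bound from (a) over $|\eta'|\leq H'/g$.
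\end{proof}

\subsection{Equidistribution of the lines}

Let $\cX$ be the set of $\xi\in\fa$ within distance $TH$ of $\cF$ for which $\xi\fa^{-1}$ is admissible.
We first show that the planes $\omega^\perp$ cover $\cX$ evenly.
Put
\[
r(\xi)=\#\{\omega\in\Omega:\xi\cdot\omega=0\},\qquad r_0(\xi)=\frac6\pi Z_0^2\sum_{\Pi\in\cP}\frac1{|\xi\Pi|}.
\]
The combination of Cauchy's inequality, cross products and the large sieve in the next proof follows Heath-Brown's treatment of bilinear sums in \cite{HB2}.

\begin{lemma}
\label{lem:planes}
We have $\sum_{\xi\in\cX}|r(\xi)-r_0(\xi)|\ll Y^2B^2R^{-1/2}$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_1\Pi_2$, where $\Pi_2$ contains the factors from $J_2$ fixed sets, and choose $J_2$ so that $S=Z_0Z^{J_2/3}$ lies in $[Y^{1.1},Y^{1.1}Z]$.
Put $U=YB/S$ and $X=S^2/U$.
Then
\[
Y^{0.3}\leq X\leq Y^{0.32},\qquad X^2\leq S\leq U.
\]
We have $\xi\cdot\omega_0\Pi=\beta\cdot\omega_0\Pi_2$ with $\beta=\xi\Pi_1$ and $|\beta|\asymp U$.
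The ideal $\beta\fa^{-1}$ is prime to $c$ and has at most two distinct prime factors above any $p$, both of degree one.
It is therefore not divisible by $p\OO$, so $\beta$ is primitive.
Each $\beta$ arises from $O(1)$ pairs $(\xi,\Pi_1)$, since $N\beta$ has $O(1)$ prime factors exceeding $Z$.

Let $w$ be the indicator function of the set of all $\omega_0\Pi_2$.
For primitive $\omega\in\fa^*$ put
\[
w_0(\omega)=\sum_{\Pi_2:\ |\omega/\Pi_2|\leq Z_0}\frac1{|N\Pi_2|},
\]
and put $w_0(\omega)=0$ otherwise.
Since $\sum|N\Pi_2|^{-1}\leq1$, the function $b=w-w_0$ is bounded by $1$.
It is supported on primitive vectors of length $O(S)$.

\emph{The contribution of $w_0$.}
Let $s(\beta)\ll U^{1/2}$ be the length of the shortest nonzero vector of the lattice $\beta^\perp$.
The ellipse $\{\omega\in\RR^3:\beta\cdot\omega=0,\ |\omega/\Pi_2|\leq Z_0\}$ has area $\pi Z_0^2|N\Pi_2||\beta|/|\beta\Pi_2|$ and diameter $O(S)$.
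Counting its primitive lattice points by M\"obius inversion gives
\[
\sum_{\omega\in\beta^\perp}w_0(\omega)=\frac6\pi Z_0^2\sum_{\Pi_2}\frac1{|\beta\Pi_2|}+O\Big(\frac{S\log Y}{s(\beta)}\Big).
\]
The main terms add up over $\Pi_1$ to $r_0(\xi)$.
By lemma \ref{lem:count}(b), $O(U^2s^2)$ vectors $\beta$ have $s(\beta)\leq s$.
The errors therefore total $\tO(SU^{5/2})=\tO(Y^2B^2X^{-1/2})$, which is acceptable.

Now fix a smooth even function $\Theta\geq0$ of compact support in $\RR^3\setminus\{0\}$, with $\Theta(\beta/U)\geq1$ for all our $\beta$.
By Cauchy's inequality it remains to prove that
\begin{equation}
\label{eq:variance}
E:=\sum_{\beta\text{ primitive}}\Theta(\beta/U)\Big|\sum_{\omega\in\beta^\perp}b(\omega)\Big|^2\ll\frac{S^4U}{R}.
\end{equation}

\emph{Small moduli.}
Let $y\bmod q$ be a residue class in $\ZZ^3$ with $\gcd(y,q)=1$.
By M\"obius inversion, a convex subset $\mathcal K$ of the ball of radius $X_0\geq1$ about $0$ contains
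\[
\mathrm{vol}(\mathcal K)\,q^{-3}\prod_{p\nmid q}(1-p^{-3})+O(X_0^2)
\]
primitive vectors in this class.
Multiplication by $\Pi_2$ scales volumes by $|N\Pi_2|$, and it permutes these classes if $q<Z$.
Applying the formula for each $\Pi_2$, to $\omega_0$ in $w$ and to $\omega$ in $w_0$, we find that the main terms cancel.
Thus for any cube $C$, any $q<Z$ and any class $y$,
\begin{equation}
\label{eq:smallmoduli}
\sum_{\omega\in C,\ \omega\equiv y\bmod q}b(\omega)\ll Z^{J_2}Z_0^2+S^2\ll S^3/Z_0.
\end{equation}

\emph{The variance.}
Two primitive vectors $\omega,\omega'$ define the same point of $\PP^2(\ZZ/h\ZZ)$ exactly when $h\mid\omega\times\omega'$.
This is an equivalence relation, so each inner sum in
\[
\sum_{h\geq1}\ \sum_{\beta\text{ primitive}}\Theta(h\beta/U)\sum_{\substack{\omega,\omega'\in\beta^\perp\\ h\mid\omega\times\omega'}}b(\omega)b(\omega')
\]
is nonnegative, and the whole expression is at least $E$.
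The terms with $\omega'=\pm\omega$ give $O(S^2U^2)=O(S^4U/X)$ by lemma \ref{lem:count}(b).
In the other terms $\omega\times\omega'=\pm gh\beta$ for a positive integer $g\ll X$.
Their total is $2\sum_gE_g$, where
\[
E_g=\sum_{g\mid\omega\times\omega'}b(\omega)b(\omega')\,\Theta\Big(\frac{\omega\times\omega'}{gU}\Big).
\]
Lemma \ref{lem:count}(a) gives $E_g\ll S^2U^2$, so the $g\leq X/R$ contribute $O(S^4U/R)$.

For $g>X/R$ we cover the support of $b$ by $O(R^{15})$ disjoint cubes $C$ of side $S/R^5$.
On a pair of cubes the factor $\Theta$ varies by $O(R^{-4})$.
By lemma \ref{lem:count}(a) with $X'=UR$, only $O(S^2U^2R^2)$ pairs satisfy $g\mid\omega\times\omega'$.
We may therefore replace $\Theta$ by a constant on each pair of cubes, at a total cost of $O(S^4U/R^2)$.

Put $\hat b_C(\theta)=\sum_{\omega\in C}b(\omega)e(\theta\cdot\omega)$.
A point $P\in\PP^2(\ZZ/g\ZZ)$ is a union of at most $g$ residue classes.
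By Cauchy's inequality and Parseval's identity, what remains of $E_g$ is
\[
\ll R^{15}\sum_C\sum_P\Big|\sum_{\omega\in C\cap P}b(\omega)\Big|^2\leq\frac{R^{15}}{g^2}\sum_C\sum_{y\bmod g}|\hat b_C(y/g)|^2.
\]
Reducing $y/g$ to lowest terms and summing over $X/R<g\ll X$, we obtain
\begin{equation}
\label{eq:largesieve}
\ll\frac{R^{17}}{X}\sum_C\sum_{q\ll X}\frac1q\sum_{\substack{y\bmod q\\ \gcd(y,q)=1}}|\hat b_C(y/q)|^2.
\end{equation}
The large sieve \cite{Hux} bounds the sum of $|\hat b_C|^2$ over any $\rho$-separated subset of $\RR^3/\ZZ^3$ by $O((S+\rho^{-1})^3\sum_{\omega\in C}|b(\omega)|^2)$.
Here $\rho\gg X^{-2}\geq S^{-1}$, so the terms $q>R^{18}$ contribute $O(S^6R^{-18})$ to the triple sum.
For $q\leq R^{18}$, (\ref{eq:smallmoduli}) gives $\hat b_C(y/q)\ll q^3S^3/Z_0$.
These terms contribute $O(R^{15+162}S^6Z_0^{-2})=O(S^6R^{-23})$.
Hence (\ref{eq:largesieve}) is $O(S^6/(XR))=O(S^4U/R)$, which proves (\ref{eq:variance}).
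\end{proof}

We now pass from planes to lines.
Let $W(\xi)$ be the number of $\eta$ for which $(\xi,\eta)$ is a line, and put $W_0(\xi)=2H|\cV|\,r_0(\xi)/|\xi|$.

\begin{lemma}
\label{lem:lines}
We have $\sum_{\xi\in\cX}|W(\xi)-W_0(\xi)|\lesssim\cN R^{-1/2}$.
\end{lemma}

\begin{proof}
Consider a pair $(\xi,\omega)\in\cX\times\Omega$ with $\xi\cdot\omega=0$.
There are $O(Y^2B^2)$ such pairs.
Since $\xi$ is primitive, there is $\eta_0$ with $\xi\times\eta_0=\omega$.
Let $\theta\xi$ be the Euclidean projection of $\eta_0$ to $\RR\xi$.
The solutions of $\xi\times\eta=v\omega$ are $\eta=v\eta_0-j\xi$ with $j\in\ZZ$, and
\begin{equation}
\label{eq:eta}
|\eta|^2=(v\theta-j)^2|\xi|^2+v^2|\omega|^2/|\xi|^2.
\end{equation}
For $v\in\cV$ the last term is $O(H^2/Z^2)$.
Put $\rho=H/|\xi|$.
Then $|\eta|\leq H$ implies $|v\theta-j|\leq\rho$, and it is implied by $|v\theta-j|\leq\rho(1-1/Z)$.

Call the pair \emph{exceptional} if $\|q\theta\|\leq Q^6/V$ for some $1\leq q\leq Q^7$, where $\|\cdot\|$ is the distance to the nearest integer.
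By (\ref{eq:eta}) there is then an $\eta$ with $\xi\times\eta=q\omega$ and $|\eta|\ll Q^7Y/V$.
Lemma \ref{lem:count}(c) shows that there are $\tO(Y^2B^2Q^{14}/V)=\tO(Y^2B^2Q^{-6})$ exceptional pairs.
Each accounts for at most $V$ lines, so these pairs cause an error $\tO(\cN/Z)$.

For any other pair and $1\leq h\leq Q$, Dirichlet's theorem gives a reduced fraction $a/q$ with $q\leq V/Q^6$ and $|h\theta-a/q|\leq Q^6/(qV)\leq q^{-2}$.
Necessarily $q>Q^6$.
The set $\cV$ is the product of two sets of integers of size $\asymp V^{1/2}$, so Vinogradov's bilinear estimate \cite[Lemma~13.8]{IK} gives
\[
\sum_{v\in\cV}e(hv\theta)\lesssim V\big(q^{-1}+V^{-1/2}+q/V\big)^{1/2}\ll VQ^{-3}.
\]
By the Erd\H{o}s--Tur\'an inequality and $Q^{-1}\ll\rho/Z$, the pair accounts for $2\rho|\cV|+\tO(\rho V/Z)$ lines.
Thus $\sum_{\xi\in\cX}|W(\xi)-2\rho|\cV|r(\xi)|\lesssim\cN/Z$, and lemma \ref{lem:planes} finishes the proof.
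\end{proof}

Let $\varphi=\mathbf 1_\cF/W_0$, so that $\varphi\lesssim Y^3/\cN$.
Lemma \ref{lem:lines} gives
\[
\Sigma=\sum_{\text{lines }(\xi,\eta)}\varphi(\xi)G(\xi)+\tO(Y^3R^{-1/2}).
\]
For $1\leq t\leq T$ and $\xi\in\cX$ we have $W_0(\xi-t\eta)=W_0(\xi)(1+O(1/Z))$.
Only $O(Y^3/Z)$ lattice points lie within $TH$ of the boundary of $\cF$.
By lemma \ref{lem:lines} again, we may replace $\varphi(\xi)$ by $\varphi(\xi-t\eta)$ within the same error.
We then shift $\xi$ and average over $t$.
Writing $\EE_t$ for $T^{-1}\sum_{1\leq t\leq T}$, we find
\begin{equation}
\label{eq:averaged}
\Sigma=\sum_{\text{lines }(\xi,\eta)}\varphi(\xi)\,\EE_tG(\xi+t\eta)+\tO(Y^3R^{-1/2}).
\end{equation}

By lemma \ref{lem:count}(c) there are $O(\cN)$ lines with $\xi\in\cF$, and $O(\cN/Z)$ of them have $\eta$ imprimitive.
Suppose that $\eta$ is primitive and $\ell^2\mid N\eta$ for a prime $\ell\in(Z,2Z]$.
Then $\eta$ lies in one of $O(1)$ ideals of norm $\ell^2$ or $\ell^3$.
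The nonzero elements of such an ideal have length $\gg\ell^{2/3}$, so $O(H'^3/\ell^2)$ of them have length at most $H'$.
By lemma \ref{lem:count}(a), these $\eta$ belong to $O(\cN\sum_\ell\ell^{-2})=O(\cN/Z)$ lines with $\xi\in\cF$.

Let $\cL$ be the set of lines with $\xi\in\cF$ and $\ell^2\nmid N\eta$ for all primes $\ell\in(Z,2Z]$.
For $\lambda=(\xi,\eta)\in\cL$ put $G_\lambda(t)=G(\xi+t\eta)$.
In view of (\ref{eq:averaged}), theorem \ref{thm:multiples} follows once we show that
\begin{equation}
\label{eq:goal}
\EE_t\Big|\sum_{\lambda\in\cL}z_\lambda G_\lambda(t)\Big|\ll\cN Z^{-\delta_0}
\end{equation}
for all $|z_\lambda|\leq1$ and some $\delta_0=\delta_0(k,\epsilon,A)>0$.

\subsection{The summand along a line}

For $\lambda\in\cL$, let $\sigma(\lambda)$ be the set of the $J$ primes dividing the corresponding $N\Pi$.

\begin{lemma}
\label{lem:reciprocity}
The set $\cL$ can be partitioned into $O(D^2)$ classes with the following property.
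To each class belongs a set $\cG$ of at most $Y^{O(1)}$ functions on $\ZZ$, bounded by $1$ and closed under multiplication, such that each $\lambda$ in the class satisfies
\begin{equation}
\label{eq:factorization}
G_\lambda(t)=\Psi_\lambda(t)\prod_{p\leq2Z}g_{\lambda,p}(t)+O(1/Z)\qquad(1\leq t\leq T)
\end{equation}
with $\Psi_\lambda\in\cG$. The functions $g_{\lambda,p}$ have the following properties.
\begin{enumerate}
\item[(a)] Each $g_{\lambda,p}$ is bounded by $1$ and is periodic modulo a power of $p$ not exceeding $T^{1/4}$. The product of these periods over $p$ is at most $Y^{O(1)}$.
\item[(b)] Let $\ell$ belong to one of the last $J$ sets of primes. If $\ell\notin\sigma(\lambda)$, then $g_{\lambda,\ell}=1$. If $\ell\in\sigma(\lambda)$, then
\[
g_{\lambda,\ell}(t)=e\Big(\frac{F_1(t)\overline{F_2(t)}}{\ell^{2k-1}}\Big)\qquad\text{whenever }\ell\nmid F_2(t).
\]
Here $F_1,F_2\in\ZZ[t]$ have degree at most $3k$, $F_2\not\equiv0\bmod\ell$, and the reduction of $F_1/F_2$ modulo $\ell$ has a finite pole.
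\end{enumerate}
\end{lemma}

\begin{proof}
We factor $\Phi(\fn)$ for $\fn=\fd(\xi+t\eta)\fa^{-1}$, where $\fd$ is $\fd_1$ or $\fd_2$ and $d=N\fd$.
In case (ii) we multiply the factorization for $\fd_1$ by the conjugate of that for $\fd_2$.

Put $u_i=\xi^{(i)}+t\eta^{(i)}$ and $F=u_1u_2u_3\in\ZZ[t]$.
The sign of $F$ is constant on $[0,T]$.
In this range $n:=N\fn=dF(t)/a$, where $a=\pm N\fa$ and $F/a\in\ZZ[t]$.
Thus $\alpha_j/n^j=\gamma_jF^{-j}$ with $\gamma_j=\alpha_j(a/d)^j$.

Since $\eta^{(i)}u_{i'}=\omega_{i'i}+\eta^{(i')}u_i$, we have
\begin{equation}
\label{eq:expansion}
F^{-j}=u_i^{-j}\prod_{i'\neq i}\Big(\frac{\eta^{(i)}}{\omega_{i'i}}\Big)^j\Big(1+\frac{\eta^{(i')}u_i}{\omega_{i'i}}\Big)^{-j}.
\end{equation}
Let $P_{ij}=\sum_{b=1}^j\kappa_{ijb}u_i^{-b}$ be the principal part of $F^{-j}$ at $u_i=0$, so that $F^{-j}=\sum_iP_{ij}$.
By (\ref{eq:expansion}), $\kappa_{ijb}$ is an integer polynomial in the conjugates of $\eta$ and the two numbers $1/\omega_{i'i}$, of degree at most $2j-b$ in each of the latter.
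In particular $\Delta^k\kappa_{ijb}$ is an algebraic integer and $|\kappa_{ijb}|\leq Y^{O(1)}$.
We define
\[
P(t)=\sum_{j=1}^k\sum_{i=1}^3\gamma_j^{(i)}P_{ij}(t),
\]
which lies in $\QQ(t)$ by symmetry.

For $y\in\QQ_p$ let $\psi_p(y)=e(\{y\}_p)$, where $\{y\}_p$ is the $p$-adic fractional part.
Then $\prod_p\psi_p(y)=e(y)$ for $y\in\QQ$.
When working at $p$, we regard the conjugates as elements of $\overline{\QQ}_p$.
If $p\mid n$ and $\fn$ is admissible at $p$, we number them so that the first comes from the prime above $p$ dividing $\fn$.
Then $u_2,u_3$ are units, and for admissible $\fn$ we have
\[
\Phi(\fn)=\chi(n)\prod_{p\mid n}\psi_p\Big(\sum_j\gamma_j^{(1)}F^{-j}\Big).
\]
Multiplying by $1=e(P)\prod_p\psi_p(-P)$ gives
\begin{equation}
\label{eq:product}
\Phi(\fn)=\chi(n)\,e(P(t))\prod_pg_p(t).
\end{equation}
Here $g_p(t)=0$ if $\fn$ is not admissible at $p$, and otherwise
\begin{equation}
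\label{eq:gp}
g_p(t)=
\begin{cases}
\psi_p(-P(t)) & \text{if } p\nmid n,\\[1mm]
\psi_p\Big(\sum_j\sum_{i=2,3}(\gamma_j^{(1)}-\gamma_j^{(i)})P_{ij}(t)\Big) & \text{if } p\mid n.
\end{cases}
\end{equation}
This defines $g_p$ on all of $\ZZ$.
The case that occurs, and the first conjugate, depend only on $t\bmod p$.

If $p\nmid cd\Delta$, then every $\omega_{ii'}$ is a unit, so at most one $u_i$ is a nonunit.
Hence $\fn$ is admissible at $p$, the argument of $\psi_p$ is integral, and $g_p=1$.

\emph{The primes $p\leq2Z$.}
Let $e_p=v_p(cD\Delta)$, and suppose $e_p\geq1$.
The argument of $\psi_p$ in (\ref{eq:gp}) is a sum of terms $\kappa u_i^{-b}$ with $b\leq k$, $v_p(\kappa)\geq-ke_p$ and $v_p(u_i)\leq v_p(a)\leq e_p$.
Changing $t$ by a multiple of $p^{(2k+1)e_p}$ changes $u_i^{-b}$ by an element of valuation at least $ke_p$.
So $g_p$ has period $p^{(2k+1)e_p}$.
This remains true after we absorb the local components of $\chi(n)$ into the $g_p$ with $p\mid c$.
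By (\ref{eq:smooth}) we have $p^{e_p}\leq(2Z)^6$, so each period is at most $(2Z)^{18k}\leq T^{1/4}$.
Their product divides $(cD\Delta)^{2k+1}$.
This proves (a).

\emph{The primes $\ell$ in (b).}
If $\ell\notin\sigma(\lambda)$, then $\ell\nmid cD\Delta$ and $g_\ell=1$.
Let $\ell\in\sigma(\lambda)$.
Then $\ell$ is unramified and $v_\ell(\Delta)=2$.
So one minor, say $\omega_{12}$, has valuation $1$, and the other two are units.
In particular $F\not\equiv0\bmod\ell$.
If $\eta^{(1)}$ were a nonunit, then $\xi^{(1)}$ would be a unit and $\eta^{(2)}$ a nonunit, giving $\ell^2\mid N\eta$.
Hence $\eta^{(1)}$ is a unit, and likewise $\eta^{(2)}$.

The coefficients $\ell^{2k-1}\kappa_{ijb}$ are integral at $\ell$.
They vanish modulo $\ell$ unless $i\in\{1,2\}$, $j=k$ and $b=1$.
By (\ref{eq:expansion}), $\ell^{2k-1}\kappa_{1k1}$ is congruent to a unit times $\binom{2k-2}{k-1}$, so it is a unit.
Since $\sum_i\ell^{2k-1}P_{ik}=\ell^{2k-1}F^{-k}$ reduces to zero, we obtain the congruence of rational functions
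\[
\ell^{2k-1}P\equiv(\gamma_k^{(1)}-\gamma_k^{(2)})\,\frac{\ell^{2k-1}\kappa_{1k1}}{u_1}\pmod\ell.
\]
In case (ii), $\gamma_j$ is to be replaced here by $\alpha_ja^j(d_1^{-j}-d_2^{-j})$.
In both cases $\gamma_k^{(1)}-\gamma_k^{(2)}$ is a unit, because of the primes we discarded.
Thus (b) holds with $F_2=F^k$ and $F_1\equiv-\ell^{2k-1}F^kP\bmod\ell^{2k-1}$.

\emph{The primes $p>2Z$.}
These do not divide $c\Delta$, so only those dividing $d$ matter.
Let the first conjugate come from the prime $\fp\mid\fd$ above $p$.
The polynomial $E=u_2u_3\in\ZZ_p[t]$ is nonzero modulo $p$, and $\fn$ is admissible at $p$ exactly when $p\nmid E(t)$.
As $d$ is squarefree, (\ref{eq:gp}) takes the form
\[
g_p(t)=\mathbf 1_{p\nmid E(t)}\,\psi_p\Big(\frac{A_0(t)}{p^kE(t)^k}\Big),\qquad A_0\in\ZZ_p[t],\quad\deg A_0\leq2k.
\]
We classify the lines by the points of $\PP^2(\FF_p)$ given by the coefficients of $E$, for all such prime factors $\fp$ of the $\fd_i$.
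There are $O(1)$ such factors, hence $O(D^2)$ classes.

Fix one polynomial $E_0$ occurring in a class.
Any other is $E=\mu(E_0+pE_1)$ with $\mu\in\ZZ_p^\times$, $E_1\in\ZZ_p[t]$ and $\deg E_1\leq2$.
Wherever $p\nmid E_0(t)$, we have
\[
E^{-k}\equiv\mu^{-k}\sum_{0\leq b<k}\binom{-k}{b}p^bE_1^bE_0^{-k-b}\pmod{p^k}.
\]
Thus $g_p$ is one of the functions
\[
\mathbf 1_{p\nmid E_0(t)}\,\psi_p\Big(\frac{A_1(t)}{p^kE_0(t)^{2k}}\Big),\qquad A_1\in\ZZ_p[t],\quad\deg A_1\leq4k.
\]
They form a group under multiplication, of order at most $p^{k(4k+1)}$.

\emph{The real place.}
On $[0,T]$ we have $|t\eta^{(i)}/\xi^{(i)}|\ll1/Z$.
Hence $P$ differs there by $O(1/Z)$ from its Taylor polynomial of some fixed degree $n_0=O(1)$.
Rounding the coefficients, we see that $e(P(t))$ is within $O(1/Z)$ of $e(A_2(t)/T^{n_0+1})$ for some $A_2\in\ZZ[t]$ of degree at most $n_0$.
These functions form a group of order at most $Y^{O(1)}$.
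We take $\cG$ to be the product of this group with those found for the primes $p>2Z$.
\end{proof}

\subsection{Short exponential sums}

The next lemma is a form of the $q$-analogue of van der Corput's method; compare \cite{GR}, \cite{HB1} and \cite[Lemmas 3.3 and 3.4]{Lee}.

\begin{lemma}
\label{lem:vdc}
Let $\ell$ be a prime and $n\geq1$, with $\ell^n\leq T^{1/4}$.
Let $F_1,F_2\in\ZZ[t]$ have degree at most $n_1$, with $F_2\not\equiv0\bmod\ell$, and suppose that $F_1/F_2$ has a finite pole modulo $\ell$.
Put $g(t)=e(F_1(t)\overline{F_2(t)}/\ell^n)$ if $\ell\nmid F_2(t)$, and $g(t)=0$ otherwise.
If $g_1,\dots,g_m$ are bounded by $1$ and have periods prime to $\ell$ and at most $T^{1/2}$, then
\[
\EE_t\,g(t)g_1(t)\cdots g_m(t)\ll_{n_1,m}\ell^{-2^{-m-1}}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large in terms of $n_1$ and $m$, and we induct on $m$.
For $m=0$, the average is within $O(1/\ell)$ of the average over $t\bmod\ell^n$.
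If $n=1$, this is $O(\ell^{-1/2})$ by Weil's bound for nonconstant rational functions of bounded degree \cite{MM}.
If $n\geq2$, we average over the shifts $t+h\ell^{n-1}$.
Only those $t$ with $(F_1/F_2)'(t)\equiv0\bmod\ell$ survive.
This derivative is nonzero modulo $\ell$, as the pole has order less than $\ell$, so the average is $O(1/\ell)$.

For $m\geq1$, let $q$ be the period of $g_m$ and put $\tilde g=gg_1\cdots g_{m-1}$.
Shifting $t$ by $hq$ with $1\leq h\leq\ell$ changes the average by $O(1/\ell)$.
Averaging over $h$ and applying Cauchy's inequality gives
\[
|\EE_t\,\tilde g(t)g_m(t)|^2\ll\frac1\ell+\max_{1\leq h<h'\leq\ell}\big|\EE_t\,\tilde g(t+hq)\overline{\tilde g(t+h'q)}\big|.
\]
The last average has the original form, with $m-1$ periodic factors and the rational function $(F_1/F_2)(t+hq)-(F_1/F_2)(t+h'q)$.
This function has a finite pole modulo $\ell$.
Otherwise the poles of $F_1/F_2$ would be invariant under a nonzero translation, and there would be at least $\ell$ of them.
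The induction hypothesis now applies.
\end{proof}

\subsection{Removing the large modulus}

We now prove (\ref{eq:goal}).
The set $\sigma(\lambda)$ determines $\Pi$, which leaves $O(Z_0^3)$ choices for $\omega$.
The lattice $\omega^\perp$ contains the independent vectors $\xi,\eta$ of length $O(Y)$.
It therefore has $O(Y^2/|\omega|)=O(Z^{1723k})$ points of such length.
It follows that at most $Z^{3500k}$ lines of $\cL$ share the same set $\sigma(\lambda)$.

By (\ref{eq:sizes}) and the choice of $L$, the classes of lemma \ref{lem:reciprocity} with fewer than $Z^{3500k+1}$ members contain
\[
\ll D^2Z^{3500k+1}\leq Y^{6-6\epsilon}Z^{3500k+1}\leq\cN/Z
\]
lines in total.
Let $\cC$ be any other class, and put
\[
U_\lambda=\prod_{p\leq2Z}g_{\lambda,p},\qquad S(t)=\sum_{\lambda\in\cC}z_\lambda\Psi_\lambda(t)U_\lambda(t).
\]
As $|\cL|\ll\cN$, it suffices to show that $\EE_t|S(t)|\ll|\cC|Z^{-\delta_0}$.

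Choose an integer $r=r(k,\epsilon,A)$ with $Z^{2r/(J+1)}\geq Z|\cG|$.
Call $(\lambda_1,\dots,\lambda_{2r})\in\cC^{2r}$ \emph{degenerate} if no prime lies in $\sigma(\lambda_i)$ for exactly one index $i$.

\begin{lemma}
\label{lem:tuples}
There are $O(|\cC|^{2r}/(Z|\cG|))$ degenerate tuples.
There is $\delta_1=\delta_1(k,\epsilon,A)\in(0,1)$ such that every other tuple satisfies
\[
\EE_t\,U_{\lambda_1}(t)\cdots U_{\lambda_r}(t)\overline{U_{\lambda_{r+1}}(t)\cdots U_{\lambda_{2r}}(t)}\ll Z^{-\delta_1}.
\]
\end{lemma}

\begin{proof}
For a degenerate tuple, choose a minimal set $\mathcal I$ of indices whose sets $\sigma(\lambda_i)$ cover the union of all $2r$ sets.
Each $i\in\mathcal I$ has a prime shared with no other index in $\mathcal I$.
By degeneracy this prime also belongs to an index outside $\mathcal I$.
Hence $|\mathcal I|\leq J(2r-|\mathcal I|)$, and at least $2r/(J+1)$ indices lie outside $\mathcal I$.
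Once the $\lambda_i$ with $i\in\mathcal I$ are fixed, each remaining $\sigma(\lambda_i)$ has $O(1)$ possibilities, so each remaining line has $O(|\cC|/Z)$.
This proves the first claim.

For any other tuple, let $\ell$ lie in exactly one $\sigma(\lambda_i)$.
By lemma \ref{lem:reciprocity}(b), the factor of our product at $\ell$ agrees with a function $g$ as in lemma \ref{lem:vdc}, with $n=2k-1$, outside $O(1)$ residue classes modulo $\ell$.
These classes contribute $O(1/Z)$.
The factors at the other primes have prime power periods at most $T^{1/4}$, and the product of these periods is at most $Y^{O(1)}$.
They can therefore be grouped into $O(1)$ functions with periods at most $T^{1/2}$.
Lemma \ref{lem:vdc} gives the second claim.
\end{proof}

For $\Psi\in\cG$, let $\cC_\Psi$ be the set of $(\lambda_1,\dots,\lambda_r)\in\cC^r$ with $\Psi_{\lambda_1}\cdots\Psi_{\lambda_r}=\Psi$.
These sets partition $\cC^r$, and
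\[
|S(t)|^r\leq\sum_{\Psi\in\cG}\Big|\sum_{(\lambda_1,\dots,\lambda_r)\in\cC_\Psi}\prod_{i=1}^rz_{\lambda_i}U_{\lambda_i}(t)\Big|.
\]
Let $n_\Psi$ be the number of degenerate tuples in $\cC_\Psi\times\cC_\Psi$.
Cauchy's inequality in $t$, applied for each $\Psi$, and lemma \ref{lem:tuples} give
\begin{align*}
\EE_t|S(t)|^r&\ll\sum_{\Psi\in\cG}\big(|\cC_\Psi|^2Z^{-\delta_1}+n_\Psi\big)^{1/2}\\
&\leq|\cC|^rZ^{-\delta_1/2}+\Big(|\cG|\sum_\Psi n_\Psi\Big)^{1/2}\ll|\cC|^rZ^{-\delta_1/2}.
\end{align*}
By H\"older's inequality, $\EE_t|S(t)|\ll|\cC|Z^{-\delta_1/(2r)}$.
This proves (\ref{eq:goal}), and with it theorem \ref{thm:multiples}.\qed

\section{Proof of theorem \ref{thm:primes}}

Fix $0<\epsilon<1/100$ and let $x$ be large.
We write $\Phi_x(\fn)=\Phi(\fn)$ if $x<N\fn\leq2x$, and $\Phi_x(\fn)=0$ otherwise.
In this section $\delta>0$ depends on $k,\epsilon,A$ and may change from line to line.
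The argument is the sieve of \cite{DFI}, arranged as in \cite[Chapter~3]{Har}.

\subsection{Linear and bilinear sums}

\begin{lemma}
\label{lem:types}
Let $a_\fd$ and $b_\fm$ be bounded, with $a_\fd$ supported on squarefree ideals.
Then
\begin{align}
\sum_{N\fd\leq x^{1/2-\epsilon}}a_\fd\sum_\fm\Phi_x(\fd\fm)&\ll x^{1-\delta},\label{eq:typeI}\\
\sum_{x^\epsilon<N\fd\leq x^{1/3-\epsilon}}a_\fd\sum_\fm b_\fm\Phi_x(\fd\fm)&\ll x^{1-\delta}.\label{eq:typeII}
\end{align}
\end{lemma}

\begin{proof}
We apply theorem \ref{thm:multiples} with $2A$ in place of $A$.
In (\ref{eq:typeI}) we take $M=x/N\fd\geq x^{1/2+\epsilon}$, so that $N\fd\leq M^{1-\epsilon}$, and use part (i).

In (\ref{eq:typeII}) we restrict to $D<N\fd\leq2D$ with $D\geq x^\epsilon$, and apply Cauchy's inequality in $\fm$.
The square of the sum is
\[
\ll\frac xD\sum_{\fd_1,\fd_2}\Big|\sum_\fm\Phi_x(\fd_1\fm)\overline{\Phi_x(\fd_2\fm)}\Big|.
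\]
Here $N\fm$ runs over a possibly empty interval $(M,M']$, with $M=x/\min(d_1,d_2)\geq x^{2/3}$ and $M'\leq2M$.
Thus $d_1d_2\leq M^{1-\epsilon}$.
We use part (ii) when $d_1\neq d_2$, and the trivial bound for the $O(D^{3/2})$ remaining pairs.
The result is $\ll x^2(D^{-1/2}+x^{-\delta})$.
\end{proof}

\subsection{The sieve}

Put $z=x^{1/3-2\epsilon}$ and $y=x^{1/2-2\epsilon}$.
Call an ideal \emph{rough} if all its prime factors have norm at least $z$.
Note that $z^4>2x$.

\begin{lemma}
\label{lem:rough}
Let $\mathcal E$ be either $\{\OO\}$ or the set of prime ideals with norm in $[z,y]$.
Then
\[
\sum_{\fe\in\mathcal E}\ \sum_{\fm\ \mathrm{rough}}\Phi_x(\fe\fm)\ll x^{1-\delta}.
\]
\end{lemma}

\begin{proof}
We detect roughness by $\sum\mu(\fd)$, the sum running over the divisors $\fd$ of $\fm$ composed of primes of norm less than $z$.
The terms with $N\fd\leq x^\epsilon$ are covered by (\ref{eq:typeI}), since $\fe\fd$ is squarefree, determines $\fe$ and $\fd$, and has norm at most $x^{1/2-\epsilon}$.

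Number the prime ideals in order of increasing norm, and let $\iota(\fn)$ be the least index of a prime factor of $\fn$.
If $N\fd>x^\epsilon$, we multiply the prime factors of $\fd$ in decreasing order of index until the norm first exceeds $x^\epsilon$, and call the product $\fd'$.
Then $\fd'$ runs over a set of squarefree ideals with $x^\epsilon<N\fd'\leq x^{1/3-\epsilon}$.
The quotient $\fd/\fd'$ is any squarefree divisor of $\fm/\fd'$ whose prime factors have index less than $\iota(\fd')$.
Summing over this quotient and writing $\fn=\fe\fm/\fd'$, we are left with
\[
\sum_{\fd'}\mu(\fd')\sum_{\fn:\ \iota(\fn)\geq\iota(\fd')}b_\fn\Phi_x(\fd'\fn),\qquad b_\fn=\#\{\fe\in\mathcal E:\fe\mid\fn\}\leq3.
\]
All indices are at most $6x$, so the condition $\iota(\fn)\geq\iota(\fd')$ is detected by
\[
\int_0^1e\big(\theta(\iota(\fn)-\iota(\fd'))\big)\sum_{0\leq h\leq6x}e(-h\theta)\,d\theta.
\]
This separates the variables at the cost of a factor $O(\log x)$, and (\ref{eq:typeII}) applies.
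\end{proof}

Subtracting the two cases of lemma \ref{lem:rough} gives
\[
\sum_{\fn\ \mathrm{rough}}\Phi_x(\fn)\big(1-\#\{\fp\mid\fn:N\fp\leq y\}\big)\ll x^{1-\delta}.
\]
Each $\fn$ here has at most three prime factors, counted with multiplicity.
Primes have weight $1$.
A product of two primes has weight $0$ unless both have norm exceeding $y$.
By the prime ideal theorem, the number of these exceptions is
\[
\ll_K\frac x{\log x}\sum_{y<N\fp\leq\sqrt{2x}}\frac1{N\fp}\ll_K\frac{\epsilon x}{\log x}.
\]
The products of three primes have bounded weight, and their number is
\[
\ll_K\frac x{\log x}\Big(\sum_{z\leq N\fp\leq2x/z^2}\frac1{N\fp}\Big)^2\ll_K\frac{\epsilon^2x}{\log x}.
\]
Hence $\sum_{x<N\fp\leq2x}\Phi(\fp)=O_K(\epsilon x/\log x)+O(x^{1-\delta})$.
We apply this, with $A$ doubled, to dyadic intervals between $x^{1/2}$ and $x$, and bound the remaining terms trivially.
Since $\epsilon$ is arbitrary, theorem \ref{thm:primes} follows.\qed

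\subsection{Digits and Kloosterman sums}

\begin{proof}[Proof of corollary \ref{cor:digits}]
Let $\alpha$ be a root of $f$ and $K=\QQ(\alpha)$.
Take $\chi$ trivial, and take $c$ divisible also by the discriminant of $f$ and the square of its leading coefficient.
For $p\nmid c$, the roots $\nu\in\ZZ_p$ correspond to the primes of $K$ of degree one above $p$.

Consider the points
\[
\big(\{\nu/p^j\}_p,\{\nu^2/p^j\}_p\big)_{1\leq j\leq k}\in(\RR/\ZZ)^{2k}.
\]
Up to $O(1)$, their Weyl sum at a nonzero frequency $(h_j,h_j')_j$ is $\sum_{N\fp\leq x}\Phi(\fp)$ with $\alpha_j=h_j\alpha+h_j'\alpha^2$.
The last nonzero $\alpha_j$ is irrational, so theorem \ref{thm:primes} applies with $k$ replaced by its index.
By Weyl's criterion the points are equidistributed.
Finally, $\{\nu/p^j\}_p=a_{j-1}/p+O(1/p)$, and similarly for $\nu^2$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:kloosterman}]
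For $p\nmid6a$ and $k\geq2$, stationary phase gives \cite{Sm}
\[
\mathrm{Kl}_3(a;p^k)=\Big(\frac p3\Big)^k\sum_{\nu^3\equiv a\bmod p^k}e\Big(\frac{3\nu}{p^k}\Big).
\]
The first claim is theorem \ref{thm:primes} with $\chi=(\frac\cdot3)^k$, $\alpha_k=3a^{1/3}$ and the other $\alpha_j$ zero.
If $p\equiv2\bmod3$, there is exactly one root $\nu$, so $\mathrm{Kl}_3(a;p^k)^h=(-1)^{hk}e(3h\nu/p^k)$ for every $h\geq1$.
We detect the congruence on $p$ with the characters modulo $3$ and apply theorem \ref{thm:primes} with $\alpha_k=3ha^{1/3}$.
Weyl's criterion gives the second claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bur}
D.~A. Burgess.
On character sums and primitive roots.
{\em Proc. London Math. Soc. (3)}, 12:179--192, 1962.

\bibitem{DFI}
W.~Duke, J.~B. Friedlander, and H.~Iwaniec.
Equidistribution of roots of a quadratic congruence to prime moduli.
{\em Ann. of Math. (2)}, 141:423--441, 1995.

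\bibitem{Erm}
I.~Ermoshin.
The largest prime factor of an irreducible cubic polynomial.
arXiv:2602.03642, 2026.

\bibitem{FI}
J.~B. Friedlander and H.~Iwaniec.
Incomplete Kloosterman sums and a divisor problem.
{\em Ann. of Math. (2)}, 121:319--350, 1985.

\bibitem{GR}
S.~W. Graham and C.~J. Ringrose.
Lower bounds for least quadratic nonresidues.
In {\em Analytic number theory}, volume 85 of {\em Progr. Math.}, pages 269--309. Birkh\"auser, 1990.

\bibitem{Har}
G.~Harman.
{\em Prime-detecting sieves}.
Princeton University Press, 2007.

\bibitem{HB1}
D.~R. Heath-Brown.
The largest prime factor of $X^3+2$.
{\em Proc. London Math. Soc. (3)}, 82:554--596, 2001.

\bibitem{HB2}
D.~R. Heath-Brown.
Primes represented by $x^3+2y^3$.
{\em Acta Math.}, 186:1--84, 2001.

\bibitem{Ho63}
C.~Hooley.
On the number of divisors of quadratic polynomials.
{\em Acta Math.}, 110:97--114, 1963.

\bibitem{Ho64}
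C.~Hooley.
On the distribution of the roots of polynomial congruences.
{\em Mathematika}, 11:39--49, 1964.

\bibitem{Ho78}
C.~Hooley.
On the greatest prime factor of a cubic polynomial.
{\em J. Reine Angew. Math.}, 303/304:21--50, 1978.

\bibitem{Hr}
E.~Hrushovski.
Ax's theorem with an additive character.
{\em EMS Surv. Math. Sci.}, 8:179--216, 2021.

\bibitem{Hu}
X.~Hu.
Large prime factors of irreducible polynomial values.
Preprint, 2026, as cited in \cite{Lee}.

\bibitem{Hux}
M.~N. Huxley.
The large sieve inequality for algebraic number fields.
{\em Mathematika}, 15:178--187, 1968.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski.
{\em Analytic number theory}.
American Mathematical Society, 2004.

\bibitem{Kel}
D.~Kelmer.
Distribution of twisted Kloosterman sums modulo prime powers.
{\em Int. J. Number Theory}, 6:271--280, 2010.

\bibitem{Kit}
Y.~Kitaoka.
Statistical distribution of roots of a polynomial modulo prime powers.
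In {\em Number theory: plowing and starring through high wave forms}, volume 11 of {\em Ser. Number Theory Appl.}, pages 75--94. World Scientific.

\bibitem{KS}
E.~Kowalski and K.~Soundararajan.
Equidistribution from the Chinese remainder theorem.
{\em Adv. Math.}, 385:107776, 2021.

\bibitem{Lang}
S.~Lang.
{\em Algebraic number theory}.
Springer, second edition, 1994.

\bibitem{Lee}
Y.~Lee.
Explicit bounds for large prime factors of values of irreducible polynomials.
arXiv:2612.42998.

\bibitem{MM}
C.~J. Moreno and O.~Moreno.
Exponential sums and Goppa codes. I.
{\em Proc. Amer. Math. Soc.}, 111:523--531, 1991.

\bibitem{Sm}
R.~A. Smith.
On $n$-dimensional Kloosterman sums.
{\em J. Number Theory}, 11:324--343, 1979.

\bibitem{Toth}
\'A.~T\'oth.
Roots of quadratic congruences.
{\em Internat. Math. Res. Notices}, (14):719--739, 2000.

\end{thebibliography}

\end{document}
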